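\documentclass[11pt]{article}
\usepackage[letterpaper,margin=0.9in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\renewcommand{\paragraph}[1]{\vspace{0.15cm}\noindent{\bf #1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\tO}{\tilde{O}}

\title{Maximal Matching Below the Square-Root Barrier\\ in Massively Parallel Computation with Strongly Sublinear Memory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ghaffari and Uitto [SODA'19] computed a maximal matching in $\tO(\sqrt{\log n})$ rounds of Massively Parallel Computation (MPC) with $n^{\delta}$ memory per machine. For general graphs, this exponent has not been improved for any constant $\delta<1$. We give an algorithm with round complexity $\tO(\log^{0.48} n)$ for every constant $\delta>2/3$, using polynomial total memory. The same bound follows for $2$-approximate minimum vertex cover and $(1+\eps)$-approximate maximum matching. The algorithm has two parts.
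\begin{itemize}
\item \textbf{Nearly maximal fractional matching.} We split the graph into a part of low threshold rank, which one machine simulates from a sample, and small pieces, whose behavior can be predicted from a few of their vertices.
\item \textbf{From nearly maximal to maximal.} We remove the remaining slack by routing it along random walks. This merges vertices into regions until each region has few outgoing links, and the resulting instance can be solved exactly.
\end{itemize}
\end{abstract}

\section{Introduction and Related Work}
We show that maximal matching can be solved in polynomially fewer than $\sqrt{\log n}$ rounds with strongly sublinear memory per machine.

\paragraph{The MPC model:} The input graph has $n$ vertices and is distributed over machines with $n^\delta$ words of memory each~\cite{KSV10}. In a round, each machine computes within its memory, and then sends and receives at most $n^\delta$ words. We allow $\poly(n)$ machines and do not bound local running time. Sorting, broadcasting and summation take $O(1)$ rounds~\cite{GSZ11}, and hence so does multiplying matrices of polynomial size. The notation $\tO$ hides $\poly(\log\log n)$ factors, and w.h.p.\ means with probability $1-n^{-c}$ for a constant $c$ of our choice.

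\paragraph{State of the Art:} A maximal matching can be found in $O(1)$ rounds with memory $n^{1+\Omega(1)}$~\cite{LMSV11}, and in $O(\log\log n)$ rounds with linear memory~\cite{BHH19}. For constant $\delta<1$, Ghaffari and Uitto~\cite{GU19} gave the following bound, which we also use as a subroutine.

\begin{theorem}[\cite{GU19}]\label{thm:GU}
For every constant $\delta>0$, a maximal matching and a maximal independent set (MIS) of a graph of maximum degree $\Delta$ can be computed w.h.p.\ in $\tO(\sqrt{\log\Delta})$ rounds.
\end{theorem}

Onak~\cite{Ona18} independently obtained $\tO(\sqrt{\log n})$ rounds for constant approximations. Faster algorithms are known for graphs of small arboricity~\cite{GGJ20}. The known lower bound is $\Omega(\log\log n)$, conditionally and for component-stable algorithms~\cite{GKU19,CDP21}. Recent papers~\cite{GG25,LLU26} list Theorem~\ref{thm:GU} as the state of the art for general graphs.

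\paragraph{The Square-Root Barrier:} To simulate $R$ rounds of a distributed algorithm, the method of~\cite{GU19} gathers $R$-hop balls in a graph of degree $2^{\Theta(R)}$. These fit in a machine only for $R=O(\sqrt{\log n})$. Azarmehr, Behnezhad, Ghafari and Sudan~\cite{ABGS25} proved that non-adaptive local exploration needs $\Delta^{\Omega(\log\Delta/\log\log\Delta)}$ queries even for a constant approximation, which rules out the natural way of shrinking these balls. The barrier was recently passed for orientation, densest subgraph and coreness~\cite{GG25,MPS26}. Those algorithms peel at a fixed threshold, and Mitrovi\'c, Pan and Sheu~\cite{MPS26} leave comparable progress for matching as an open problem.

\paragraph{Our Result:}
\begin{theorem}\label{thm:main}
For every constant $\delta>2/3$, there is an MPC algorithm with $n^\delta$ memory per machine and $\poly(n)$ total memory that w.h.p.\ computes a maximal matching of any $n$-vertex graph in $\tO(\log^{12/25}n)$ rounds. The same holds for a $2$-approximate minimum vertex cover and, for every constant $\eps>0$, a $(1+\eps)$-approximate maximum matching.
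\end{theorem}

The theorem falls short of Theorem~\ref{thm:GU} in several respects. It needs $\delta>2/3$, it uses polynomial rather than near-linear total memory, some of its local computations are exhaustive searches, and it says nothing about MIS. It also remains far from $\poly(\log\log n)$ rounds.

\paragraph{The Connection to Earlier Techniques.} We avoid the bound of~\cite{ABGS25} because part of our algorithm is global: when short random walks spread out, one machine can hold a summary of the whole graph. This relation between small dense sets and threshold rank is due to Arora, Barak and Steurer~\cite{ABS15}. Our treatment of small pieces uses multiplicative weights, the idea behind graph containers~\cite{KW82}, and the boosting proof of weak regularity~\cite{TTV09}. It is then compressed by sampling and graph exponentiation, as in~\cite{GU19}. The merging of regions resembles leader contraction for connectivity~\cite{ASSWZ18} and is analyzed by a standard entropy argument. The rounding is a variant of R\"odl's nibble. Keeping fresh vertices in reserve, as it does, also appears in~\cite{LLU26}.

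\subsection*{Roadmap}
Section~\ref{sec:warm} reduces Theorem~\ref{thm:main} to a fractional problem. Section~\ref{sec:near} solves that problem approximately, and Section~\ref{sec:exact} makes the solution exact. Two proofs are deferred to the appendix.

\section{Warm Up: Reduction to Fractional Matching}\label{sec:warm}
\paragraph{Definitions.} Assume that $n$ is large, and fix
\[
\gamma=(\delta-2/3)/10,\qquad k_1=\log^{1/5}n,\qquad k_2=\log^{1/25}n,\qquad t=n^{1/k_2}.
\]
For a vector $x$ on edges, $x(v)=\sum_{e\ni v}x_e$ is the \emph{load} of $v$. We write $x(A,B)=\sum_{u\in A,v\in B}x_{uv}$, and $x[U]$ for the sum over the edges inside $U$. For a vector $c$ on vertices, $c(A)=\sum_{v\in A}c_v$. Inequalities between vectors are coordinatewise. A fractional matching is a vector $x\ge0$ with all loads at most $1$, and it \emph{saturates} $v$ if $x(v)\ge1-1/n$.

\begin{theorem}\label{thm:frac}
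Let $G$ have at most $n^{1+\gamma}$ edges, and let $t^{400}\le D\le n^{1/10}$. In $\tO(\log^{12/25}n)$ rounds we can w.h.p.\ compute a fractional matching $x$ with all $x_e\le1/D$, and an edge set $E_0$ of maximum degree at most $D^3$, such that every edge outside $E_0$ has a saturated endpoint.
\end{theorem}

Sections~\ref{sec:near} and~\ref{sec:exact} prove this theorem. The next lemma is proved in Appendix~\ref{app:round}.

\begin{lemma}\label{lem:round}
Let $x$ and $D$ be as above, with $D$ an integer. Let $\Delta\ge D$ and $L=\lfloor\log D/(\log\log n)^3\rfloor$. In $O(\log\log n)$ rounds we can compute a matching such that any fixed set of at most $\Delta$ saturated vertices w.h.p.\ contains at most $\zeta\Delta$ unmatched vertices, where $\zeta=\Theta(2^{-L})$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Matched vertices are always deleted. First suppose that there are $m\le n^{1+\gamma}$ edges. While the maximum degree is at most $\Delta\ge t^{4001}$, apply Theorem~\ref{thm:frac} and Lemma~\ref{lem:round} with $D=\lfloor\Delta^{1/10}\rfloor$. Let $U$ be the set of saturated vertices left unmatched. W.h.p.\ every vertex has at most $\zeta\Delta$ neighbors in $U$.

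Let $U'\subseteq U$ consist of the vertices with at least $2\sqrt\zeta\Delta$ unmatched neighbors. Each unmatched vertex outside $U$ proposes to a random neighbor in $U'$, if it has one. A vertex of $U'$ receives at least $\sqrt\zeta\Delta/(\zeta\Delta)\gg\log n$ independent proposals in expectation, so w.h.p.\ it receives one, and we match it. Every remaining edge is in $E_0$ or has an endpoint in $U\setminus U'$. Hence the maximum degree is now at most $2\sqrt\zeta\Delta+D^3$.

Thus $\log\Delta$ shrinks by a factor $1-\Omega((\log\log n)^{-3})$. After $\tO(1)$ repetitions we have $\Delta<t^{4001}$, and Theorem~\ref{thm:GU} finishes in $\tO(\sqrt{\log t})=\tO(\log^{12/25}n)$ rounds.

If $m>n^{1+\gamma}$, we use filtering~\cite{LMSV11}. Sample each edge with probability $n^{1+\gamma}/(2m)$ and compute a maximal matching of the sample. By a union bound over vertex sets, w.h.p.\ every set spanning more than $4m/n^\gamma$ edges spans a sampled edge. So at most $4m/n^\gamma$ edges remain, and $O(1)$ repetitions suffice. The other two problems are treated in Section~\ref{sec:impl}.
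\end{proof}

\begin{trivlist}\item[]\textbf{Remark on precision.} We describe computations over the reals and carry them out with $\poly(\log n)$-bit numbers. The identities maintained in Section~\ref{sec:exact} then hold up to additive errors, which each of the $o(\log n)$ updates amplifies by a factor $n^{O(1)}$. The total error is below $n^{-10}$. Truncating negative entries and scaling the final vector by $1-n^{-2}$ restores feasibility, within the margin allowed by the definition of saturation.\end{trivlist}

\section{Nearly Maximal Fractional Matching}\label{sec:near}
\begin{theorem}\label{thm:oracle}
Let $\log^{0.01}n\le k\le\log^{1/5}n$ and $\eta=n^{-1/k}$. Consider a graph with at most $n^{1+\gamma}$ edges, with vertex capacities $c_v$ and edge targets $y_e$ in $[n^{-10},n^{10}]$. In $\tO(k^2+\sqrt{\log n/k})$ rounds we can w.h.p.\ compute $x\ge0$ with $x(v)\le c_v$ and $x_e\le\eta^{-4}y_e$, such that every edge $e$ is \emph{settled}: either $x_e\ge y_e$, or $e$ has an endpoint $v$ that is \emph{tight}, meaning $x(v)\ge(1-\eta)c_v$.
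\end{theorem}

\paragraph{Intuitive Discussion.} We first settle every edge that does not lie in a small dense piece. The pieces fit in machines, but they compete for the capacity of shared vertices. Each vertex lies in only $n^{O(1/k)}$ pieces, so multiplicative weights resolve this competition in $O(\log n/k)$ steps. To simulate many steps at once, a piece must predict its response from a small sample of its vertices. It can do so except on much smaller dense subsets, and those become new pieces, which is also progress.

\subsection{Splitting Off Small Pieces}
Let $H$ be a graph with $m\le n^{1+\gamma}$ edges and no isolated vertices. Write $\deg$ for degrees in $H$, and let $\pi(v)=\deg(v)/2m$. For a subgraph $F\subseteq H$, the operator $(P_Ff)(u)=\sum_{uv\in F}f(v)/\deg(u)$ is self-adjoint on $L^2(\pi)$ and has norm at most $1$. Let $\rho=\lceil n^{1/3+3\gamma}\rceil$.

\begin{lemma}\label{lem:split}
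In $O(k)$ rounds we can w.h.p.\ move some edges of $H$ into \emph{pieces} of at most $8n^{2/3}$ edges each, with every vertex in $n^{O(1/k)}$ pieces, such that for every subgraph $F$ of the remaining graph, $P_F$ has at most $\rho$ eigenvalues of absolute value at least $\eta^{13}$.
\end{lemma}
\begin{proof}
Let $h=\lfloor\gamma k/26\rfloor$ and $J=n^{2/(3h)}$. Use the inner product $\langle p,p'\rangle=\sum_z p(z)p'(z)/\deg(z)$. Each vertex $v$ keeps a subprobability vector $p_v$, initially the point mass at $v$. Before step $i=1,\dots,h$ we will have $\|p_v\|^2\le\beta:=J^{1-i}$ for all $v$.

In step $i$, let $q_u=\sum_v p_v/\deg(u)$, summing over the current neighbors of $u$. Then $\|q_u\|^2\le\beta$. Remove each edge $uv$ with $\langle q_u,p_v\rangle>\beta/J$ or $\langle q_v,p_u\rangle>\beta/J$. The new vector $p'_u$ is the same sum over the remaining neighbors. Since $0\le p'_u\le q_u$, we get $\|p'_u\|^2\le\langle q_u,p'_u\rangle\le\beta/J$.

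We now cover the removed edges. Let $g_v(z)=\max(p_v(z),q_v(z))/\deg(z)$. Then
\[
\sum_z\deg(z)g_v(z)\le2,\qquad\sum_z\deg(z)g_v(z)^2\le2\beta,\qquad\sum_v\deg(v)g_v(z)\le2,
\]
where the last bound holds because $\sum_v\deg(v)p_v(z)$ starts at $\deg(z)$ and never increases. For each $z$ and each $\lambda=2^j\beta/(8J)\le1$ with $j\ge0$, select the set $\{v:g_v(z)\ge\lambda\}$ with probability $\min(1,J'\deg(z)\lambda^2/\beta)$, where $J'=CJ^2\log n$ for a large constant $C$. Such a set has total degree at most $2/\lambda\le16n^{2/3}$. By the second bound, each vertex is w.h.p.\ in $O(J')$ selected sets.

A removed edge $uv$ has $\sum_z\deg(z)g_u(z)g_v(z)>\beta/J$. By the first bound, the terms with $\min(g_u,g_v)<\beta/(8J)$ contribute at most half of this threshold. By Cauchy--Schwarz and the second bound, the other terms satisfy $\sum_z\deg(z)\min(g_u(z),g_v(z))^2\ge\beta/(16J^2)$. So w.h.p.\ some selected set contains both $u$ and $v$, and we assign $uv$ to its piece.

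At the end, row $u$ of $P_F^h$ is at most $p_u$ entrywise. Therefore $\operatorname{tr}P_F^{2h}\le\sum_u\deg(u)\|p_u\|^2\le2mn^{-2/3}$. The number of large eigenvalues is at most $2mn^{-2/3}\eta^{-26h}\le\rho$.
\end{proof}

\subsection{Simulating the Low-Rank Part on One Machine}
We use the following result of Halko, Martinsson and Tropp~\cite[Theorem 1.2]{HMT11}. Let $A$ be an $N\times N$ matrix with $N\ge2\rho$, let $\Omega$ be an $N\times2\rho$ Gaussian matrix, and let $\Pi$ project onto the range of $(AA^{\top})^jA\Omega$. Then $\mathbb E\|A-\Pi A\|\le O(\sqrt N)^{1/(2j+1)}\sigma_{\rho+1}(A)$.

Take $j=\lceil\log n\rceil$. For $F$ as in Lemma~\ref{lem:split}, this gives an operator $\hat P$ with squared Hilbert--Schmidt norm at most $2\rho$ such that $\|P_F-\hat P\|\le\eta^{10}$, except with probability $O(\eta^3)$. (If $N<2\rho$, take $\hat P=P_F$.) Computing it takes $O(\log\log n)$ rounds, by repeated squaring and by gathering a $2\rho\times2\rho$ Gram matrix on one machine.

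\begin{lemma}\label{lem:top}
In the setting of Theorem~\ref{thm:oracle}, in $\tO(k^2)$ rounds we can w.h.p.\ compute $x$ with $x(v)\le c_v$ and $x_e\le\eta^{-4}y_e/2$, and partition the unsettled edges into pieces of at most $8n^{2/3}$ edges, with each vertex in at most $K=n^{O(1/k)}$ pieces.
\end{lemma}
\begin{proof}
We run $O(k)$ batches. In a batch, let $H$ consist of the $m$ unsettled edges that are not yet in pieces, and apply Lemma~\ref{lem:split}. For each remaining edge $e=uv$, let $\psi_e=\min(c_u/\deg(u),c_v/\deg(v),y_e)$. Group these edges into $O(k)$ classes of the form $\psi\le\psi_e<\psi/\eta$, and process the classes in turn. Let $F$ be the edges of the current class that are still unsettled. Each of their endpoints has remaining capacity $s_v>\eta c_v$, and $\psi\deg(v)\le c_v$.

Run $\eta^{-6}$ steps, with all endpoints initially \emph{active}. Let $f_\tau$ indicate the active vertices in step $\tau$. The step adds $\eta^3\psi$ to each edge of $F$ with two active endpoints. This raises the load of an active vertex $v$ by $\eta^3\psi\deg(v)(P_Ff_\tau)(v)$. The vertex estimates this increase by replacing $P_Ff_\tau$ with
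\[
g_\tau(v)=\frac1{|Z_\tau|}\sum_{z\in Z_\tau}\frac{\hat P(v,z)f_\tau(z)}{\pi(z)},
\]
where $Z_\tau$ is a fresh sample of $\lceil\rho\eta^{-20}\rceil$ vertices from $\pi$. It becomes inactive for good once its estimated load reaches $(1-3\eta^2)s_v$.

One machine gathers the entries of $\hat P$ between sampled vertices, which take $\rho^2n^{o(1)}\le n^\delta$ words. It simulates all steps on the samples and broadcasts the result. Every vertex then computes its own values $f_\tau(v)$ and $g_\tau(v)$, and in $O(1)$ further rounds also $(P_Ff_\tau)(v)$.

Call $v$ \emph{bad} if $\sum_\tau|g_\tau(v)-(P_Ff_\tau)(v)|>1$. We discard the new flow on edges at bad vertices. For any other vertex, both the estimation error and the increase in one step are at most $\eta^3\psi\deg(v)\le\eta^2s_v$. So its new load never exceeds $s_v$, and it is at least $(1-4\eta^2)s_v$ if $v$ becomes inactive. Call $v$ \emph{spoiled} if it has more than $\eta^5\deg(v)$ bad neighbors. A vertex that is neither bad nor spoiled loses at most $\eta^2c_v$ by the discarding, so it is tight if it became inactive.

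Suppose $\|P_F-\hat P\|\le\eta^{10}$. Since $Z_\tau$ is independent of $f_\tau$, the sampling variance in $L^2(\pi)$ is at most $2\rho/|Z_\tau|$, and so $\mathbb E\|g_\tau-P_Ff_\tau\|^2=O(\eta^{20})$. Hence the bad vertices have expected measure $O(\eta^8)$, and the spoiled ones $O(\eta^3)$.

An unsettled edge that avoids these vertices stayed active throughout, so it received $\eta^{-3}\psi>\psi_e$. Thus $\psi_e\ne y_e$, and the edge has an endpoint with $c_v<\psi\deg(v)/\eta$. Such an endpoint has at most $\eta^2\deg(v)$ edges that received this much. In total, $O(\eta^2m)$ edges of $F$ remain unsettled in expectation.

A batch therefore multiplies the expected value of $m$ by at most $\eta$, and it adds at most $\eta^{-3}y_e$ to each edge. After $O(k)$ batches, $m=0$ w.h.p.
\end{proof}

\subsection{The Response of One Piece}
\paragraph{Definitions.} For a small constant $c_0>0$, let
\[
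q=\Big\lfloor c_0\sqrt{\log n/(k\log\log n)}\Big\rfloor,\qquad\Gamma=2^{10q},\qquad\theta=1/k,\qquad R=2^{qk}.
\]
Fix a piece with vertex set $V$. It comes with a \emph{base allocation} $\mu$ of capacities to its vertices. We rescale all capacities and targets so that $\mu(V)=1$, and we assume $\mu_v\ge n^{-O(1)}$. An allocation $a$ is \emph{admissible} if $5^{-q}\mu\le a\le5^q\mu$.

\paragraph{The Plan for a Known Allocation.} Given an admissible $\hat a$, start with $\hat x=0$, with all edges \emph{live}, and with $r=n^{O(1)}$ such that every $v$ has at most $r\mu_v$ live edges. While $r\ge1$, do the following.
\begin{enumerate}
\item While some nonempty $U$ with $\mu(U)\le1/R$ spans at least $r\mu(U)^{1+\theta}$ live edges, take an inclusion-minimal such $U$. Its live edges are \emph{postponed to $U$} and are no longer live.
\item Raise $\hat x$ on all live edges at the same rate, by up to $2\cdot5^q/r$. An edge stops being live when an endpoint reaches $\hat x(v)=\hat a_v$, or when $\hat x_e$ reaches $\Gamma^2y_e$. In the second case it is \emph{capped}.
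\item Halve $r$.
\end{enumerate}
After Step 2, a vertex with more than $r\mu_v/2$ live edges would have load above $\hat a_v$. So the bound on live degrees is maintained, and no edge is live at the end. Define $\phi_v=\hat x(v)/\hat a_v\in[0,1]$.

\begin{observation}\label{obs:plan}
(A) Every edge is postponed, is capped, or has an endpoint with $\phi_v=1$. (B) For every $v$, the sum of $\mu(U)^\theta$ over the sets $U\ni v$ chosen in Step 1 is $O(\log n)$. (C) Every $U\subseteq V$ has $\hat x[U]\le\Gamma\mu(U)^{1+\theta}$.
\end{observation}
\begin{proof}
(A) is immediate. For (B), minimality implies that $U\setminus\{v\}$ spans fewer than $r(\mu(U)-\mu_v)\mu(U)^\theta$ live edges. So at least $r\mu_v\mu(U)^\theta$ edges at $v$ are postponed to $U$. The sum is therefore at most $1$ for each of the $O(\log n)$ values of $r$. For (C), after Step 1 every $U$ spans at most $rR^\theta\mu(U)^{1+\theta}$ live edges. For $\mu(U)>1/R$ this follows from the degree bound. Summing over $r$ gives $\hat x[U]\le O(\log n)\,5^q2^q\mu(U)^{1+\theta}$.
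\end{proof}

Let $(Pf)(v)=\sum_u\hat x_{uv}f(u)/\mu_v$, a self-adjoint operator on $L^2(\mu)$. Let $\mathcal V$ be the span of its eigenfunctions with eigenvalue of absolute value at least $\Gamma^{-20}$. Appendix~\ref{app:rank} derives the following from (C).

\begin{lemma}\label{lem:rank}
$\dim\mathcal V\le\Gamma^{O(k\log\log n)}$.
\end{lemma}

Each $\hat g\in\mathcal V$ defines two \emph{tests}:
\[
\hat B=\{v:\hat g(v)\ge\Gamma^{-10}\},\qquad\hat A=\{u:\hat x(u,V\setminus\hat B)\le\Gamma^{-5}\hat x(u)\}.
\]
By Sauer's lemma there are at most $n^{O(1+\dim\mathcal V)}$ distinct tests. An allocation $a$ \emph{fits} the plan if $|\sum_{v\in T}\phi_v(a_v-\hat a_v)|\le\Gamma^{-10k-3}$ for every test $T$. The next lemma shows that the plan then predicts the load of every vertex, with no exceptions.

\begin{lemma}\label{lem:realize}
If an admissible $a$ fits the plan, then there is an $x$ with $\Gamma^{-2}\hat x\le x\le\Gamma^{22}\hat x$ and $|x(v)-\phi_va_v|\le2\mu_v/\Gamma$ for all $v$.
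\end{lemma}
\begin{proof}
Write $\ell_v=\phi_va_v$ and $\hat\ell_v=\hat x(v)$. Both are at most $\Gamma\mu_v$, and $\ell\le\Gamma\hat\ell$. It suffices to find $0\le x\le\Gamma^{21}\hat x$ with loads within $\mu/\Gamma$ of $\ell$, and then add $\Gamma^{-2}\hat x$. Apply Hoffman's circulation theorem to the bipartite double cover, and average the two copies of each edge. This shows that such an $x$ exists if, for all $A,B\subseteq V$,
\begin{equation}\label{eq:hall}
\ell(A)\le\ell(B)+\Gamma^{21}\hat x(A,V\setminus B)+\sigma/\Gamma,\qquad\text{where }\sigma=\mu(A)+\mu(B).
\end{equation}
Since $\ell(A)\le\Gamma\sigma$, we may assume $\hat x(A,V\setminus B)\le\Gamma^{-20}\sigma$. If $\sigma\le\Gamma^{-10k}$, then (C) gives $\hat x(A,B)\le2\Gamma^{-9}\sigma$. So $\ell(A)\le3\Gamma^{-8}\sigma$, and (\ref{eq:hall}) holds.

Otherwise, let $g=P\mathbf 1_A\le\Gamma$, let $\hat g$ be its projection onto $\mathcal V$, and let $\hat A,\hat B$ be the tests of $\hat g$. We have $\|g-\hat g\|^2\le\Gamma^{-40}\sigma$. So the set $X=\{|g-\hat g|\ge\Gamma^{-10}/2\}$ has measure at most $4\Gamma^{-20}\sigma$. We make three estimates.
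\begin{itemize}
\item On $\hat B\setminus X$ we have $g\ge\Gamma^{-10}/2$, while $\sum_{v\notin B}\mu_vg(v)\le\Gamma^{-20}\sigma$. Hence $\mu(\hat B\setminus B)\le3\Gamma^{-10}\sigma$, and $\ell(\hat B)\le\ell(B)+3\Gamma^{-9}\sigma$.
\item Outside $\hat B\cup X$ we have $g\le\frac32\Gamma^{-10}$. Summing separately over $V\setminus B$, over $X$ and over the rest gives $\hat x(A,V\setminus\hat B)\le2\Gamma^{-10}\sigma$. By the definition of $\hat A$, it follows that $\ell(A\setminus\hat A)\le2\Gamma^{-4}\sigma$.
\item We have $(1-\Gamma^{-5})\hat\ell(\hat A)\le\hat x(\hat A,\hat B)\le\hat\ell(\hat B)\le2\Gamma\sigma$. Hence $\hat\ell(\hat A)\le\hat\ell(\hat B)+4\Gamma^{-4}\sigma$.
\end{itemize}
Since $a$ fits the plan and $\sigma>\Gamma^{-10k}$, the vectors $\ell$ and $\hat\ell$ differ by at most $\Gamma^{-3}\sigma$ on each of $\hat A$ and $\hat B$. Chaining these bounds gives $\ell(A)\le\ell(B)+O(\Gamma^{-3})\sigma$.
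\end{proof}

\begin{lemma}\label{lem:learn}
Let $a$ be an unknown admissible allocation. From the values of $a$ at $\Gamma^{O(k\log\log n)}$ independent samples from $\mu$, the piece can w.h.p.\ find an admissible $\hat a$ such that $a$ fits the plan for $\hat a$.
\end{lemma}
\begin{proof}
Let $\epsilon=\Gamma^{-10k-3}$, and start with $\hat a=\mu$. Compute the plan, and use fresh samples to estimate $\sum_{v\in T}\phi_v(a_v-\hat a_v)$ within $\epsilon/4$ for all tests $T$. By Hoeffding's inequality and Lemma~\ref{lem:rank}, $\Gamma^{O(k\log\log n)}$ samples suffice. If all estimates have absolute value below $\epsilon/2$, stop.

Otherwise, take a test $T$ with a larger estimate. Add $\pm(\epsilon/4)\phi_v\mu_v$ to $\hat a_v$ for $v\in T$, with the sign of the estimate, and clip to the admissible range. The quantity $\sum_v(a_v-\hat a_v)^2/\mu_v$ starts below $\Gamma$ and drops by at least $\epsilon^2/16$. So there are $\Gamma^{O(k)}$ iterations.
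\end{proof}

Plans, tests and the vector of Lemma~\ref{lem:realize} can all be found by search in space $n^{2/3+o(1)}$.

\subsection{Simulation in the MPC Model}
We now settle the pieces of Lemma~\ref{lem:top}. Let $s_v$ be the remaining capacity of $v$. Each piece $C$ has a weight $w_{C,v}$ at each of its vertices, and $v$ keeps a number $W_v\ge\sum_Cw_{C,v}$. Initially $w_{C,v}=1$ and $W_v=K$. The \emph{allocation} of $C$ is $a_{C,v}=w_{C,v}s_v/(2W_v)$.

We work in phases. The allocation at the start of a phase is the base allocation, and a superscript $0$ denotes values at that time. A phase simulates $q$ \emph{hops}, each consisting of three steps.
\begin{enumerate}
\item Each piece $C$ applies Lemma~\ref{lem:learn} to its current allocation, and obtains a plan and numbers $\phi_{C,v}$.
\item Each vertex estimates $F_v=\sum_C\phi_{C,v}w_{C,v}$. It uses $2^{O(q)}$ fresh samples, each equal to $C$ with probability $w^0_{C,v}/W^0_v$ and empty with the remaining probability. Since $w_{C,v}/w^0_{C,v}\le2^q$, the estimate $\tilde F_v\ge0$ is w.h.p.\ within $2^{-5q}W^0_v$ of $F_v$.
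\item With $f=\tilde F_v/(2W_v)$, multiply $s_v$ by $1-f$, multiply $W_v$ by $1+f$, and multiply $w_{C,v}$ by $1+\phi_{C,v}/2$.
\end{enumerate}
Throughout the phase, $\sum_Cw_{C,v}\le W_v+q2^{-5q}W_v^0$, so $f\le0.55$. Hence all allocations are admissible, $s_v\ge3^{-q}s^0_v$, and $s_vW_v$ does not increase.

After the $q$ hops, each piece adds to $x$ the vector of Lemma~\ref{lem:realize} for each hop. The load added at $v$ differs from the simulated decrease of $s_v$ by at most $q(2^{-5q}+2/\Gamma)s_v^0\le3^{-q}s_v^0/2$. So capacities are respected. We reset $s_v$ to the true remaining capacity, which changes it by a factor in $[1/2,3/2]$, and we double $W_v$. Capped edges now have $x_e\ge y_e$.

Finally, we delete settled edges, and move each other postponed edge to a new piece for the first set $U$ to which it was postponed. This piece gets weights $w_{C,v}\mu(U)^\theta/\log^2n$, and $C$ keeps $w_{C,v}/2$. By Observation~\ref{obs:plan}(B), the total weight at $v$ does not increase. A piece drops the vertices at which it has no edges.

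\begin{lemma}\label{lem:phases}
All edges are settled after $O(\log n/(kq))$ phases.
\end{lemma}
\begin{proof}
Let $uv$ be unsettled after $j\le(\log n)/q$ phases, and let $C$ be its current piece. Let $\Pi$ be the product of the numbers $\mu(U)$ over the times it moved, and let $N_u$ count the hops in which its piece had $\phi_u=1$. A phase multiplies $s_uW_u$ by at most $3$, and $s_u>\eta c_u$. Therefore
\begin{equation}\label{eq:weights}
(3/2)^{N_u}\,\Pi^\theta(\log n)^{-2j}\le w_{C,u}\le W_u\le3^jK/\eta .
\end{equation}
The ratio $s_z/W_z$ never increases at any vertex $z$. So the total allocation of the piece containing $uv$ grows by at most $(3/2)^q$ per phase, and a move multiplies it by at most $\mu(U)^{1+\theta}$. It is thus at most $n^{O(1)}\Pi^{1+\theta}$. By (\ref{eq:weights}) it is at least $a_{C,u}\ge n^{-O(1)}\Pi^\theta$. Hence $\Pi\ge n^{-O(1)}$. This also justifies, inductively, the assumption $\mu_v\ge n^{-O(1)}$.

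Each move has $\mu(U)\le1/R$, so there were $O(\log n/(kq))$ moves. Also $\Pi^\theta\ge n^{-O(1/k)}$, so (\ref{eq:weights}) gives $N_u=O(\log n/k+j\log\log n)$, and likewise for $v$. By Observation~\ref{obs:plan}(A), each phase without a move adds at least $q$ to $N_u+N_v$. Since $q\gg\log\log n$, we get $j=O(\log n/(kq))$, which is less than $(\log n)/q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:oracle}]
All sampling distributions of a phase are known at its start, so we draw all samples then. Form a digraph in which each piece points to its sampled vertices and each vertex points to its sampled pieces. Its out-degree is $Q=2^{O(qk\log\log n)}$.

The behavior of a node in the $q$ hops is determined by the nodes within distance $2q$. For small $c_0$ there are at most $Q^{2q+1}\le n^\gamma$ of them, each described by $n^{2/3+o(1)}$ words. Graph exponentiation gathers them on one machine in $O(\log q)$ rounds. Each piece then learns its allocations from all its vertices and finishes the phase.

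By Lemma~\ref{lem:phases}, all phases together take $\tO(\sqrt{\log n/k})$ rounds. They add at most $\Gamma^{24}y_e\log n\le y_e/\eta$ to each edge. Lemma~\ref{lem:top} accounts for the rest.
\end{proof}

\section{From Nearly Maximal to Maximal, and Implications}\label{sec:exact}
\paragraph{Intuitive Discussion.} Theorem~\ref{thm:oracle} leaves a small slack at tight vertices, and repeating it until the slack is negligible is too slow. Instead, we use the flow that is already present. Changing it along alternating walks moves slack between vertices. If the flow is spread out, many vertices can exchange slack freely, and they can be treated as one. This shrinks the instance by a factor of about $t$ per iteration. What remains has out-degree $t^{O(1)}$, which is small enough to solve directly.

\subsection{Regions and Routing}
\paragraph{Definitions.} We maintain a fractional matching $x$ and its slack $c_v=1-x(v)$, starting with $x=0$. Whenever $c_v$ falls below $n^{-3}$, we permanently treat it as $0$. A vertex is \emph{open} if $c_v>0$, and \emph{closed} otherwise. An edge is \emph{live} if it is outside $E_0$ and both endpoints are open. Our goal is to have no live edges.

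The open vertices are partitioned into \emph{regions}, initially singletons. Region $i$ has weight $b_i=c(i)$, and $f(i)$ denotes the total load of its vertices under an edge vector $f$. A \emph{link} is the set of live edges between two regions, or inside one region, in which case it is a \emph{loop}.

A vertex vector $z$ is \emph{balanced} if it is supported on open vertices and sums to zero on every region. We maintain a linear map $\Phi$ from balanced vectors to edge vectors, such that $\Phi z$ has load vector $z$, and $|\Phi z|\le\xi x$ whenever $|z|\le c$. Initially $\Phi=0$ and $\xi=0$. We will always have $\xi=o(1/\log n)$.

\begin{observation}[Updates]\label{obs:update}
Let $f,c'\ge0$ satisfy $f(v)\le30c_v$ and $c'_v\le30c_v$ for all $v$, and $f(i)+c'(i)=b_i$ for all regions. Then we can add $f$ to $x$ and correct the result so that the new slack is $c'$. This multiplies $\xi$ by at most $60$.
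\end{observation}
\begin{proof}
The vector $z_v=c_v-c'_v-f(v)$ is balanced and $|z|\le60c$. So $x'=x+f+\Phi z\ge x/2+f$ has slack $c'$. The same map $\Phi$ works for $x'$ and $c'$, with $60\xi$ in place of $\xi$.
\end{proof}

Let $d=t^4$. A \emph{coarse call} is an application of Theorem~\ref{thm:oracle} with $\eta=\eta_1:=n^{-1/k_1}$, and it takes $\tO(\log^{2/5}n)$ rounds. A \emph{fine call} has $\eta=\eta_2:=d^{-20}$, that is, $k=k_2/80$, and it takes $\tO(\log^{12/25}n)$ rounds. Targets are $y_e=D^{-2}$ unless smaller ones are specified. After every call, the edges that received at least $D^{-2}$ are moved to $E_0$.

\paragraph{The Walk.} Suppose we have a tentative update: vectors $f,s\ge0$ with $f(i)+s(i)=b_i$. Suppose also that each open vertex is marked \emph{tight} or \emph{loose}, and that the tight vertices of region $i$ hold at most $b_i/2$ of $s$. Let $\sigma_i$ be the amount held by its loose vertices, and let $\tilde b_i=f(i)+\sigma_i\in[b_i/2,b_i]$.

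From region $i$, the \emph{walk} crosses an edge $e$ with probability $f_e/\tilde b_i$ for each endpoint of $e$ in $i$. With the remaining probability $\sigma_i/\tilde b_i$ it is \emph{absorbed at $i$}, and moves to a permanent state $\dagger$.

A \emph{$\pi$-route} from $i$ is obtained by stopping the walk within $T$ steps and conditioning in such a way that no trajectory gains more than a factor $1/\pi$ in probability. To \emph{send} an amount $a$ along it, add $a$ to the odd-numbered edges of the trajectory, subtract $a$ from the even-numbered ones, and take the expectation. For one trajectory, this raises $f(i)$ by $a$. It changes the load of the last region by $-a$ if the number of edges is even, and by $a$ if it is odd. All other changes cancel within regions. The expectations are matrix products, computable in $O(\log T)$ rounds.

\begin{lemma}\label{lem:route}
Suppose each region $i$ sends amounts of total absolute value at most $\epsilon b_i$ along $\pi$-routes. Then, for some $\chi=O(\epsilon T/\pi)$, each $f_e$ changes by at most $\chi f_e$. In absolute value, the total amount ending at region $j$ is at most $\chi b_j$, and the total amount absorbed at $j$ is at most $\chi\sigma_j$.
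\end{lemma}
\begin{proof}
Start the walk from the measure $\tilde b$. By symmetry of $f$, its measure on regions is at most $\tilde b$ at every time. So in each step, at most $2f_e$ crosses $e$ and at most $\sigma_j$ is absorbed at $j$. The routes are dominated by $2\epsilon/\pi$ times this walk.
\end{proof}

When $\chi\le1/2$, we compensate for the amounts absorbed at $j$ by scaling the slack of the loose vertices of $j$, by a factor in $[1/2,3/2]$. In particular, \emph{a region can dispose of all the slack of its tight vertices by sending it along a route that ends in absorption}.

\subsection{Merging Regions}
\begin{lemma}\label{lem:merge}
With $O(k_2^2)$ coarse calls and $\tO(k_2^2)$ further rounds, we can w.h.p.\ reach a state with $\xi\le\sqrt{\eta_1}$ in which the links other than loops are oriented with out-degree at most $d$.
\end{lemma}
\begin{proof}
Write $\eta=\eta_1$. Each region is \emph{active} or \emph{dormant}, and initially all are active. An iteration \emph{considers} the live edges that have an endpoint in an active region.

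\paragraph{Computing a spread flow.} We build $f$ in stages, with capacities $c_v-f(v)$. In a stage, suppose $m_{ij}$ considered edges remain between regions $i$ and $j$. Give each of them the target
\[
y_e=\min\big(D^{-2},\ \eta^5\min(b_i,b_j)/(t\,m_{ij})\big),
\]
make a coarse call, and add the result to $f$. Drop the edges that are in $E_0$ or have an endpoint with $f(v)\ge(1-\eta)c_v$. If at least $m_{ij}/t$ edges of the link remain, declare it \emph{heavy}, orient it away from its lighter region, and drop these edges too.

After $O(k_2)$ stages no edges remain. A heavy link carries at least $\eta^5\min(b_i,b_j)/t^2$, so each region has at most $t^2\eta^{-5}\le t^3$ outgoing heavy links. Each stage puts at most $\eta\min(b_i,b_j)/t$ on a link.

Let $s_v=c_v-f(v)$, and mark $v$ tight if $s_v\le\eta c_v$. The walk moves to any particular region with probability at most $1/t$. Every edge that it crosses has an endpoint in an active region.

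\paragraph{Choosing leaders.} Let $T=C\log n$ be even, where $C$ is a large constant. Let $p_i^\ell$ be the distribution of the walk from $i$ after $\ell$ steps. Call two distributions \emph{close} if their total variation distance is at most $1/10$. Make each active region a \emph{leader} with probability $C\log n/t$.

A region $i$ is \emph{draining} if $p_i^T(\dagger)\ge1/10$. It is \emph{good} if it is not draining and, for some even $\ell\le T$, the distribution $p_i^\ell$ is close to $p_j^{\ell'}$ for some leader $j$ and some $\ell'\le T$. A good region fixes one such choice and joins the \emph{cluster} $(j,\ell')$.

We claim that w.h.p., from every region, the walk has probability at least $0.09$ of being absorbed within $2T$ steps or of visiting a good region at an even time up to $T$. Let $X_0,X_1,\dots$ be the walk, and let $M_\tau$ be the conditional distribution of $X_T$ given $X_\tau$. By the chain rule,
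\[
\sum_{\tau<T\text{ even}}\mathbb E\,\mathrm{KL}(M_{\tau+2}\|M_\tau)\le\ln(n+1),
\]
and $\mathbb E\,\mathrm{KL}(M_{\tau+1}\|M_\tau)\le\mathbb E\,\mathrm{KL}(M_{\tau+2}\|M_\tau)$. By Pinsker's inequality, some even $\tau<T$ has $\mathbb E\,Y\le10^{-3}$, where $Y$ is the sum of the distances from $M_\tau$ to $M_{\tau+1}$ and to $M_{\tau+2}$. So with probability at least $0.9$, the state $X_\tau=i$ satisfies $\mathbb E[Y\mid X_\tau=i]\le10^{-2}$.

If such an $i$ is $\dagger$ or is draining, absorption by time $2T$ has conditional probability at least $1/10$. Otherwise, with conditional probability at least $0.8$, both $X_{\tau+1}$ and $X_{\tau+2}$ are regions and both $M_{\tau+1}$ and $M_{\tau+2}$ are close to $p_i^{T-\tau}$. One of these two regions is active, and any given region occurs as one of them with probability at most $2/t$. So at least $0.4t$ active regions would make $i$ good if they were leaders, and w.h.p.\ one of them is. This proves the claim.

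\paragraph{Forming new regions.} Every region sends the slack of its tight vertices along the route given by the claim. By Lemma~\ref{lem:route}, a good region $j$ receives $O(T\eta)b_j$. This amount is nonnegative, because it arrives at even times. We spread it over $j$ in proportion to $c$, and apply Observation~\ref{obs:update}.

Tight vertices in regions that are not good are now closed. The tight vertices of each cluster form one new active region, and their new slack is $c'_v=O(T\eta)c_v$. The loose vertices of each old region form a dormant region, its \emph{remainder}.

We must extend $\Phi$ to the new regions. Let $|z|\le c'$ be balanced for them. Then the sum $z(i)$ over an old region $i$ is zero unless $i$ is good. It is $O(T\eta)b_i$ in absolute value, and these sums add up to zero over each cluster $I$.

For $i,j\in I$, the two chosen even-length distributions have a common part of mass at least $0.7$ outside $\dagger$. Condition both walks to end according to this common part. Send $z(i)b_j/b(I)$ from $i$, and the opposite amount from $j$, where $b(I)$ is the total weight of $I$. The changes at the ends cancel. Summing over all pairs gives an edge vector $\Psi z$, linear in $z$, with load $z(i)$ on every old region $i$. By Lemma~\ref{lem:route}, $|\Psi z|=O(T^2\eta)f$.

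The difference $z'$ between $z$ and the load vector of $\Psi z$ is balanced for the old regions, and $|z'|\le3c$. So the new map $z\mapsto\Psi z+\Phi z'$ works with $60\xi+O(T^2\eta)$ in place of $\xi$.

\paragraph{Termination.} There are at most $T+1$ clusters per leader. So an iteration multiplies the expected number of active regions by $O(\log^2n/t)$, and w.h.p.\ none is left after $O(k_2)$ iterations. At that point $\xi\le2^{O(k_2)}T^2\eta\le\sqrt\eta$.

Take an edge that is still live, and the last iteration that considered it. Both endpoints were loose in that iteration and stayed in dormant regions afterwards. So the edge was in a heavy link, and it now joins the successive remainders of the two regions of that link. Each final region therefore inherits at most $t^3$ outgoing links per iteration, and at most $d$ in total.
\end{proof}

\subsection{Reducing the Out-Degree}
From now on regions are not merged. We write $i\to j$ for a link with \emph{tail} $i$ and \emph{head} $j$. A link \emph{dies} when it has no live edges left. A set of links is \emph{one-way} if no region is both a head and a tail in it.

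\begin{lemma}\label{lem:drain}
Let $\mathcal L$ be a set of oriented links, without loops, of out-degree at most $d$. With one update and in $\tO(\log^{12/25}n)$ rounds, we can w.h.p.\ ensure that the surviving links of $\mathcal L$ split into a set of out-degree $O(k_2)$ and a one-way set. If $\mathcal L$ is one-way, the second set is empty.
\end{lemma}
\begin{proof}
Throughout, $c$ and $b$ denote the values at the start.

\paragraph{Making links thick.} Give each link a private copy of every vertex $v$ of its tail, with capacity $c_v/(1000d)$. Give each vertex $v$ of a head one shared copy, with capacity $c_v/10$. A coarse call on the resulting graph gives a flow $g$. Let $g_{ij}$ be its total on the link $i\to j$. The outflow of region $i$ is at most $b_i/1000$. Let $\mathrm{in}_j\le b_j/10$ be the inflow of $j$, and let $Y=\{j:\mathrm{in}_j\ge b_j/80\}$.

Multiply the flow entering each region $j$ by $\kappa_j$, where $\kappa_j=1$ for $j\notin Y$, and
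\[
\kappa_j\,\mathrm{in}_j+\sum_{j\to j'}\kappa_{j'}g_{jj'}=b_j\qquad\text{for }j\in Y.
\]
In the variables $\kappa_j\mathrm{in}_j/b_j\in[0,1]$, these equations define a contraction with ratio $0.08$ in the maximum norm. So they have a solution with $0\le\kappa_j\le80$, which repeated squaring finds in $O(\log\log n)$ rounds. Regions in $Y$ now have load exactly $b_j$, and we give them tentative slack $0$.

A region $i\notin Y$ has load at most $b_i/10$. Its vertices with a tight shared copy have weight at most $b_i/4$. Call a link out of $i$ \emph{thin} if the vertices whose copies for that link are tight have weight at most $b_i/(4d)$. Give tentative slack $0$ to the vertices with a tight shared copy or a tight copy in a thin link. They have weight at most $b_i/2$. Spread the slack of $i$ over its other vertices in proportion to $c$. This defines $s\le2c$.

Thin links and links that touch $Y$ will die in the update, so we discard them. Every remaining link $i\to j$ is \emph{thick}: $g_{ij}\ge b_i/(8000d^2)\ge b_i/d^3$. Below, links, heads and tails refer to the remaining links.

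\paragraph{Choosing sinks.} For distinct heads $j,j'$, let $\omega(j,j')$ be the total weight of their common tails. Thickness gives $\sum_{i\to j}b_i\le d^3b_j$, and so $\sum_{j'}\omega(j,j')\le d^4b_j$. Call $j'$ \emph{major for $j$} if $\omega(j,j')\ge b_j/d^4$, and \emph{minor for $j$} otherwise. At most $d^8$ heads are major for $j$. Call $j$ \emph{narrow} if the sum of $\omega(j,j')$ over minor $j'$ is less than $b_j/100$.

Let $\Lambda_0$ contain each head independently with probability $d^{-2}$. Join two narrow heads if each is major for the other, and let $\Lambda_1$ be an MIS of this graph. Theorem~\ref{thm:GU} finds it in $\tO(\sqrt{\log d})$ rounds. Put $\Lambda=\Lambda_0\cup\Lambda_1$. W.h.p., each tail has $O(k_2)$ heads in $\Lambda_0$, and
\begin{equation}\label{eq:reach}
\sum_{j'\in\Lambda}\omega(j,j')\ge b_j/d^4\qquad\text{for every head }j\notin\Lambda.
\end{equation}
For narrow $j$, this follows from the maximality of $\Lambda_1$. For other $j$, apply a Chernoff bound to the minor heads in $\Lambda_0$: the sum has mean at least $b_j/(100d^2)$ and terms below $b_j/d^4$.

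Call a link $i\to j$ with $j\in\Lambda_1$ \emph{light} if $i$ has another head that is minor for $j$. Then $b_i<b_j/d^4$. As $j$ is narrow, the tails of its light links have total weight below $b_j/100$. By the independence of $\Lambda_1$, each tail has at most one link into $\Lambda_1$ that is not light.

\paragraph{Closing the tight vertices.} Make a fine call with capacities $s$ on the light links and on the links with both ends outside $\Lambda$. Let $f$ be its result plus the scaled flow $g$, and reduce $s$ accordingly. Mark as tight the vertices that are tight in this call and those that already had $s_v=0$. They hold at most $\eta_2b_i$ of the slack of region $i$.

Consider the walk at a region $j\in\Lambda$. The scaled flow $g$ accounts for at most $b_j/10$, the incoming light links for at most $b_j/100$, and the tight slack for at most $\eta_2b_j$. So with probability at least $0.8$, the walk is absorbed or follows an outgoing light link. Such a link leads to a region of $\Lambda$ that is $d^4$ times heavier, and weights lie in $[n^{-3},n]$. Hence the walk is absorbed within $O(k_2)$ steps with probability $2^{-O(k_2)}\ge1/d$.

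By thickness and (\ref{eq:reach}), the walk from a head outside $\Lambda$ reaches $\Lambda$ in two steps with probability at least $d^{-10}$. From a tail, it reaches a head in one step with probability at least $d^{-3}$. So every region involved in the fine call has a $d^{-14}$-route of length $O(k_2)$ that ends in absorption.

Each such region sends the slack of its tight vertices along this route. Lemma~\ref{lem:route} applies with $\chi=O(k_2d^{-6})$. The resulting loads are below $30c$, so Observation~\ref{obs:update} applies. All tight vertices become closed, and all links in the fine call die.

The surviving links with head in $\Lambda$ go into $\Lambda_0$ or are not light, so they have out-degree $O(k_2)$. The other surviving links go from $\Lambda$ to its complement, so they are one-way. If $\mathcal L$ is one-way there are none of these, because $\Lambda$ contains only heads.
\end{proof}

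\subsection{Finishing}
\begin{lemma}\label{lem:star}
Let $\mathcal L$ be a one-way set of links of out-degree at most $1$, or a set of loops. One coarse call and one update make all links of $\mathcal L$ die.
\end{lemma}
\begin{proof}
Treat a region with a loop as a head without tails. Make a coarse call with capacity $c_v$ in tails and $8c_v$ in heads. At every tight tail vertex, scale its edges, by a factor at most $2$, so that its load is exactly $c_v$. Call the result $f$. Loads in heads are at most $16c_v$.

If a head $j$ has $f(j)\ge b_j$, scale all its flow down so that $f(j)=b_j$, and close all of $j$. Otherwise, its tight vertices have load at least $4c_v$, and hence weight at most $b_j/4$. Close them, and spread $b_j-f(j)$ over the other vertices of $j$ in proportion to $c$. Tail vertices get slack $c_v-f(v)$. This is a valid update, and every edge of $\mathcal L$ outside $E_0$ now has a closed endpoint.
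\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:frac}]
Apply Lemma~\ref{lem:merge}. Then apply Lemma~\ref{lem:drain} twice, the second time to the one-way set left by the first. What remains consists of loops and a set of links of out-degree $O(k_2)$.

Split the latter into $O(k_2)$ sets of out-degree $1$. Properly $3$-color the regions for each set in $O(\log^*n)$ rounds~\cite{CV86,GPS88}. The links of one set whose heads have a given color are one-way. So $O(k_2)$ applications of Lemma~\ref{lem:star} leave no live edge. These updates keep $\xi\le2^{O(k_2)}\sqrt{\eta_1}=o(1/\log n)$.

We made $O(k_2^2)$ coarse calls, two fine calls and two MIS computations. The number of rounds is
\[
\tO\big(\log^{2/25}n\cdot\log^{2/5}n+\log^{12/25}n\big)=\tO(\log^{12/25}n).
\]
Each call gives a vertex load at most $8$, so it adds at most $8D^2$ edges at that vertex to $E_0$. Thus $E_0$ has maximum degree at most $D^3$. Each call puts at most $\eta_2^{-4}D^{-2}=t^{320}D^{-2}$ on an edge, and later scalings and corrections multiply this by $O(1)$. Since there are $o(\log n)$ calls and $D\ge t^{400}$, we get $x_e\le1/D$.
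\end{proof}

\subsection{Implications on Other Problems}\label{sec:impl}
\paragraph{Vertex Cover and Approximate Matching:} The endpoints of a maximal matching form a $2$-approximate minimum vertex cover. For constant $\eps>0$, McGregor's method~\cite{McG05} reduces $(1+\eps)$-approximate maximum matching to $O(1)$ maximal matching computations on subgraphs that can be built in $O(1)$ rounds; see~\cite[Section 3.5]{GU19}. This completes the proof of Theorem~\ref{thm:main}.

\appendix
\section{Missing Proofs}
\subsection{Proof of Lemma~\ref{lem:round}}\label{app:round}
Take $D+1$ copies of $G$ and $x$. Join the copies of each vertex $v$ by a clique of \emph{padding} edges of value $(1-x(v))/D$. Now all loads equal $1$ and all values are at most $1/D$. We compute a matching of this graph and keep its edges inside the first copy.

\paragraph{The Process.} Each vertex independently gets level $j\in\{0,\dots,L\}$ with probability $a_j$, where $a_0=1/4$ and $a_j=\frac34 2^{-j}$ for $j\ge1$. Otherwise it gets no level. There are stages $j=1,\dots,L$, each with steps $i=1,\dots,I$. Let $\lambda_i=e^{(i-1)/40}$, and choose the least $I=O(\log\log n)$ with $\lambda_I\ge90L$.

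In step $i$ of stage $j$, each edge $uv$ with $u$ at level $j-1$ and $v$ at level $j$ becomes an \emph{arc} independently with probability $\lambda_ix_{uv}/a_j$. An unmatched vertex of level $j$ that has exactly one arc of this step from an unmatched vertex makes an offer along it. A vertex that receives offers accepts a random one.

All arcs can be drawn in advance, and w.h.p.\ each vertex has $\poly(\log n)$ of them. The fate of a vertex depends on its ball of radius $O(LI)$ in the graph of arcs. This ball has $D^{o(1)}$ vertices, so graph exponentiation simulates the process in $O(\log\log n)$ rounds.

\paragraph{Comparison with a Tree.} Explore such a ball, aborting if a degree exceeds the polylogarithmic bound. The number of arcs of a given type at a vertex is a sum of independent indicators, each of probability at most $D^{-1+o(1)}$. Since all loads are $1$, its mean is $\lambda_i$ at level $j-1$ and $\lambda_ia_{j-1}/a_j\le2\lambda_i$ at level $j$.

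So the ball is within total variation distance $D^{-1/2}$ of a multitype Poisson branching tree whose law does not depend on the root. This remains true conditioned on $O(\log n)$ earlier explorations that did not reach the root. Indeed, they occupy $D^{o(1)}$ vertices, and they change the level distribution of any other vertex by a factor $1\pm D^{-1+o(1)}$.

\paragraph{Analysis on the Tree.} Let $m_j$ be the probability that the root has level $j$ and is unmatched after stage $j$, with $m_0=1/4$. We show by induction that $|m_j-2^{-j}/4|\le2j\,2^{-3L}$.

In every step of stage $j$, the expected numbers of vertices matched at the two levels are equal in the finite graph. So the corresponding probabilities on the tree agree up to $O(D^{-1/2})$. Since $m_{j-1}\approx\frac23a_j$, a vertex of level $j$ is unmatched with probability at least $1/4$ throughout the stage.

Let $p_i$ be the probability that a vertex of level $j-1$ is unmatched before step $i$. Suppose $\lambda_ip_i\le1$, which holds for $i=1$. The arcs of step $i$ lead to independent subtrees. So each arc of an unmatched vertex independently brings an offer with probability at least $\frac14e^{-2\lambda_ip_i}\ge1/30$. Hence $p_{i+1}\le p_ie^{-\lambda_i/30}$, and $\lambda_{i+1}p_{i+1}\le1$ again.

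At the end of the stage, $p_{I+1}\le e^{-3L}$. Thus $m_j=a_j-m_{j-1}\pm2\cdot2^{-3L}$, which completes the induction. Altogether the root stays unmatched with probability $O(2^{-L})$.

\paragraph{Concentration.} A saturated vertex has an arc on a padding edge with probability at most $D^{o(1)}/n$. Place the given vertices in $\Delta$ slots, and let $Z$ be the number of them left unmatched in the first copy. Pick $r=\Theta(\log n)$ slots independently and uniformly, and explore their balls in turn.

A new pick has already been explored with probability at most $D^{o(1)}/\Delta$. So, conditioned on the earlier picks, it holds an unmatched vertex with probability at most $C2^{-L}$, for an absolute constant $C$. On the event that the degree bound holds, the $r$-th moment of $Z/\Delta$ is therefore at most $(C2^{-L})^r$. Markov's inequality gives $Z\le2C2^{-L}\Delta$ w.h.p. \qed

\subsection{Proof of Lemma~\ref{lem:rank}}\label{app:rank}
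Let $\theta'=\theta/6$ and $1/p=1/2+\theta'$, and let $p'$ be the conjugate exponent. Suppose $\mu(A)\le\mu(B)$. We have $\hat x(A,B)\le\Gamma\mu(A)$ from the load bound, and $\hat x(A,B)\le8\Gamma\mu(B)^{1+\theta}$ from Observation~\ref{obs:plan}(C). Their geometric mean with weights $1/2+\theta'$ and $1/2-\theta'$ gives
\[
\hat x(A,B)\le8\Gamma\big(\mu(A)\mu(B)\big)^{1/p}.
\]
Since $\mu_v\ge n^{-O(1)}$, a function with $\|f\|_p=1$ is dominated by a sum of $O(\log n)$ multiples of indicators, each of $p$-norm at most $2$. Hence $\|P\|_{p\to p'}=O(\Gamma\log^2n)\le\Gamma^2$. Also $\|P\|_{1\to1}\le\Gamma$.

Write $|f|_u$ for the norm in $L^{1/(1-u)}(\mu)$, which is nondecreasing in $u$. Riesz--Thorin interpolation gives
\[
|Pf|_{(1+4\theta')u}\le\Gamma^2|f|_u\quad\text{for }0\le u\le1/2-\theta',
\]
and $|Pf|_{1/2}\le\Gamma^2|f|_{1/2-\theta'}$. At $u=1/\log n$ we have $|f|_u=O(\|f\|_1)$. So some $h=O(k\log\log n)$ satisfies $\|P^h\|_{1\to2}=O(\Gamma^{2h})$. Therefore
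\[
\Gamma^{-40h}\dim\mathcal V\le\operatorname{tr}P^{2h}=\sum_v\mu_v\,\big\|P^h(\mathbf 1_v/\mu_v)\big\|_2^2=O(\Gamma^{4h}).\qed
\]

\end{document}
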